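\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,tcolorbox}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

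\title{Fast random matrices with exactly Gaussian marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how closely a random matrix with fast matrix-vector multiplication can imitate the Gaussian matrix, and show that the imitation can be exact. For every fixed $k$ we construct a random $m\times n$ matrix $A$ that can be applied in $O((m+n)\log\min\{m,n\})$ operations and has the following property: for any vectors $x_1,\ldots,x_k$, the joint law of $Ax_1,\ldots,Ax_k$ is \emph{equal} to the one produced by a standard Gaussian matrix. Every estimate on the Gaussian matrix that is proved by a union bound or by chaining therefore holds for $A$, with the same constants and the same probability. This covers embeddings of arbitrary sets into Euclidean space, into general normed spaces and into the Hamming cube.

The main step is an orthogonal version: a random product of $O(n\log n)$ plane rotations and reflections that sends every $k$-frame in $\R^n$ to an exactly uniformly distributed one. This number of factors is optimal. The proof shows that averaging over small blocks shrinks complex null vectors, which leads to bounds on spherical harmonics of all degrees. The remaining error is then removed by a fixed point argument in the Fourier algebra of the orthogonal group.
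\end{abstract}

\section{Introduction}

Much of the theory of data-oblivious dimension reduction is a theory of one object: the matrix $\Gamma\in\R^{m\times n}$ with independent standard Gaussian entries. After normalization, it preserves the distances in a finite set $T$ up to a factor $1\pm\epsilon$ once $m\gtrsim\epsilon^{-2}\log|T|$ \cite{JL84}. For a general set, the cardinality can be replaced by the Gaussian mean width \cite{Gor88}. The same matrix embeds subsets of $\ell_2^n$ into arbitrary normed spaces \cite{Sch06} and, when followed by a binarization, into the Hamming cube \cite{DMS21}.

Applying $\Gamma$ to a vector takes $mn$ operations, and the search for faster substitutes goes back to Ailon and Chazelle \cite{AC09}. The usual approach is to fix one Gaussian estimate and to prove it anew for a structured matrix, typically at the cost of logarithmic factors, a weaker probability bound or a restriction on the parameters. For example, Dirksen, Mendelson and Stollenwerk \cite{DMS22} recovered the two Gaussian estimates behind binary embeddings for their double circulant matrix, up to powers of $\log n$. They suggested that this Gaussian behavior should be useful far beyond that application. One is led to ask whether there is a general principle, by which a single fast matrix inherits the properties of $\Gamma$ with no loss.

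Most estimates on $\Gamma$ use very little of its distribution. A union bound uses the law of $\Gamma x$, and a chaining argument uses the law of $(\Gamma x,\Gamma y)$. They do, however, use these laws far out in the tails, so that an approximation in total variation is not enough.

\begin{tcolorbox}
We show that no approximation is necessary. There is a random matrix with near-linear multiplication time whose action on every vector, every pair of vectors, or any fixed number of vectors has exactly the Gaussian law.
\end{tcolorbox}

\subsection{Main result}

\begin{Definition}
A random matrix $A\in\R^{m\times n}$ is \emph{$k$-wise Gaussian} if $AX$ and $\Gamma X$ have the same law for every $X\in\R^{n\times k}$. A random matrix $U\in O(n)$ is \emph{$k$-wise Haar} if, for every $X\in\R^{n\times k}$, the matrices $UX$ and $OX$ have the same law, where $O$ is Haar distributed on $O(n)$.
\end{Definition}

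\begin{tcolorbox}
\begin{Theorem}\label{thm:gauss}
For every $k$ there is a constant $C(k)$ such that the following holds. For all $m$ and $n$ there is a $k$-wise Gaussian matrix $A\in\R^{m\times n}$, every realization of which can be applied to a vector using at most
$$
C(k)(m+n)\log(2\min\{m,n\})
$$
arithmetic operations.
\end{Theorem}
\end{tcolorbox}

Theorem~\ref{thm:gauss} is derived from its orthogonal counterpart. A \emph{gate} is an orthogonal matrix that acts on two coordinates and fixes the others. We say that a random matrix \emph{uses $t$ gates} if each of its realizations is a product of at most $t$ gates. Any element of $O(n)$ uses $n^2$ gates, and the normalized Walsh--Hadamard matrix $H$ uses $n\log_2n$ gates.

\begin{tcolorbox}
\begin{Theorem}\label{thm:haar}
For every $k$ and every power of two $n\geq2$ there is a $k$-wise Haar matrix $U\in O(n)$ that uses $C(k)\,n\log n$ gates. No $1$-wise Haar matrix uses fewer than $\frac12n\log_2(n/3)$ gates.
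\end{Theorem}
\end{tcolorbox}

\begin{Remark}\label{rem:sampling}
The last step in the construction of $U$ multiplies its law by a density that lies between $1-2/n$ and $1+2/n$. We do not know how to evaluate this density efficiently, and we do not claim a fast algorithm that samples the exact law. All the other steps are efficient, and they give a polynomial time sampler whose error in total variation is $o(1)$; see Section~\ref{sec:proofs}. We have made no attempt to optimize $C(k)$.
\end{Remark}

\subsection{Transferring Gaussian estimates}

Let $A$ be the matrix of Theorem~\ref{thm:gauss} for $k=2$. For unit vectors $x$ and $y$ at angle $\vartheta$, the random variable $\|Ax\|_2^2$ has the $\chi^2_m$ law, and the Hamming distance $d_H(\sign(Ax),\sign(Ay))$ has the law $\mathrm{Bin}(m,\vartheta/\pi)$. Hence the Johnson--Lindenstrauss lemma holds for $A$ with the Gaussian constants, for any number of points, in time $O(n\log m)$. In the same way, a locality sensitive hash or a random feature map built from $A$ has precisely the collision probabilities, or the mean and variance, of its Gaussian version.

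Infinite sets are covered as well. Let $G\in\R^m$ be a standard Gaussian vector. For a bounded set $T\subset\R^n$, put $\cR(T)=\sup_{x\in T}\|x\|_2$ and $\ell_*(T)=\E\sup_{x\in T}|\inr{g,x}|$, where $g\in\R^n$ is standard Gaussian.

\begin{Corollary}\label{cor:norm}
There is an absolute constant $C$ such that the following holds. Let $\|\cdot\|$ be a norm on $\R^m$ with $\|\cdot\|\leq\Lambda\|\cdot\|_2$, let $T\subset\R^n$ be bounded and let $u\geq1$. With probability at least $1-2\exp(-u^2)$,
$$
\sup_{x\in T}\big|\,\|Ax\|-\|x\|_2\,\E\|G\|\,\big|\leq C\Lambda\big(\ell_*(T)+u\cR(T)\big).
$$
\end{Corollary}

Up to absolute constants, this contains Gordon's theorem, the optimal restricted isometry estimate and the Dvoretzky--Milman theorem. It also removes the logarithmic factors, the condition relating $m$ to $n$, and the loss in probability from the main theorem of \cite{DMS22}. Below, $\cN(T,\theta)$ is the Euclidean covering number of $T$ at scale $\theta$.

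\begin{Corollary}\label{cor:binary}
There are absolute constants $c_0,\ldots,c_3$ such that the following holds. Let $T\subset RB_2^n$ and $0<\delta\leq R/2$. Assume that $\lambda\geq c_1R\sqrt{\log(R/\delta)}$, that $0<\theta\leq c_0\delta/\sqrt{\log(e\lambda/\delta)}$, and that
$$
m\geq c_2\left(\lambda^2\frac{\log\cN(T,\theta)}{\delta^2}+\lambda\frac{\ell_*^2((T-T)\cap\theta B_2^n)}{\delta^3}\right).
$$
Let $\tau$ be uniform in $[-\lambda,\lambda]^m$ and independent of $A$, and put $f(x)=\sign(Ax+\tau)$. With probability at least $1-2\exp(-c_3\delta^2m/\lambda^2)$,
$$
\sup_{x,y\in T}\Big|\frac{\sqrt{2\pi}\lambda}{m}d_H(f(x),f(y))-\|x-y\|_2\Big|\leq\delta.
$$
\end{Corollary}

Arguments that rely on the joint law of all the entries of $\Gamma$, such as Slepian's comparison lemma, do not transfer.

\subsection{Outline of the proof}

A random orthogonal matrix $U$ is $k$-wise Haar if $\E\pi(U)=0$ for every nontrivial irreducible representation $\pi$ that occurs in the polynomials in $k$ vectors. For $k=1$ these are the spaces of spherical harmonics. The proof has two parts.

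The first part, in Section~\ref{sec:generic}, shows that it suffices to make $\E\pi(U)$ smaller than a fixed negative power of $\dim\pi$, for the representations associated with $2k$ vectors. The law of $U$ can then be reweighted so that the error vanishes. Reweighting does not enlarge the support, so the number of gates is unchanged.

The second part establishes that bound in all degrees. We evaluate polynomials on complex vectors with $z^Tz=0$. If a block of coordinates is about to be rotated at random, then only the complex number $\sum_iz_i^2$, summed over that block, is relevant. Because of cancellations in this sum, $z$ can be replaced by a shorter vector, and a polynomial of degree $\ell$ gains the $\ell$-th power of the shrinking factor. This turns the problem into tail estimates for a decreasing random process (Section~\ref{sec:cone}). Degrees below a small multiple of $n$ require large deviation estimates (Sections~\ref{sec:spread} and~\ref{sec:low}), and higher degrees require a small-ball estimate (Section~\ref{sec:high}).

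\subsection{Related work}

\textbf{Fast dimension reduction.} The transforms of \cite{AC09,AL09,JPS22} combine the optimal embedding dimension with running time $O(n\log n)$, provided that the number of points is not too large; see also \cite{Chi26}. Without such a restriction, one can pass through the restricted isometry property \cite{KW11}. This costs logarithmic factors in the embedding dimension, even with the recent bound of Burstein, Iosevich and Krause \cite{BIK26} for subsampled orthogonal matrices. For general sets, Sun and Xu \cite{SX26} obtain Gordon's bound, up to logarithmic factors that do not involve $n$, from three randomized Hadamard transforms. The splitting into a sparse and a flat part in Section~\ref{sec:spread} is in the spirit of \cite{KW11,DMS22}, and the idea of improving the spread of a vector inside blocks appears in \cite{Ind07,GLR10}.

\vspace{0.2cm}
\noindent\textbf{Fast random rotations.} Pillai and Smith \cite{PS17} proved that Kac's walk on the sphere mixes in total variation after $O(n\log n)$ steps. Extensions to frames are given in \cite{PSV26,CQS26}, and approximations of a uniform rotation by randomized Hadamard transforms are studied in \cite{BKM26,ZM26}. The errors in these results are additive, and for Kac's walk this cannot be avoided: after $Cn\log n$ steps it fixes $e_1$ with probability about $n^{-2C}$ or more. Orthogonal designs \cite{OSP23} control the moments up to a prescribed degree, with a cost that grows with the degree. In Theorem~\ref{thm:haar} the number of vectors is fixed, but all degrees are matched exactly. Our shrinking step may be viewed as a complex analogue of the proportional coupling in \cite{PS17}. The lower bound in Theorem~\ref{thm:haar} is a direct application of Ailon's entropy argument \cite{Ail13}.

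\vspace{0.2cm}
\noindent\textbf{Exact and approximate independence.} Over a finite field, a random Toeplitz matrix is fast and maps every nonzero vector to an exactly uniform one \cite{MNT93}. Theorem~\ref{thm:gauss} provides a real analogue of this basic hashing primitive; we are not aware of an earlier one. The fact that very accurate approximate $k$-wise independence can be corrected to exact independence is known for bits \cite{AGM03} and for finite group actions \cite{AlL13}. Theorem~\ref{thm:generic} is a result of this type in which infinitely many constraints are met at once and the support of the measure is preserved.

\vspace{0.2cm}
\noindent\textbf{Notation.} For a matrix $Z$ we write $\|Z\|$, $\|Z\|_{2\to2}$ and $\|Z\|_{S_1}$ for the Hilbert--Schmidt, operator and trace norms. The transpose $Z^T$ involves no complex conjugation. For $I\subset[n]$, $P_I$ is the coordinate projection and $Z_I$ consists of the rows of $Z$ indexed by $I$. We put $\|x\|_{[s]}=\max_{|I|\leq s}\|P_Ix\|_2$. In Sections~\ref{sec:generic}--\ref{sec:high}, constants may depend on $k$, and $n$ is a power of two that is sufficiently large in terms of $k$. In a product of random matrices, the factors are always independent.

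\section{A generic criterion for exactness}\label{sec:generic}

The group $O(n)$ acts on the polynomials on $\C^{n\times k}$ by $f(Z)\mapsto f(g^{-1}Z)$. Let $\Irr_k$ be the set of classes of irreducible unitary representations that occur, and write $d_\pi=\dim\pi$. This set is closed under complex conjugation. If $\pi,\pi'\in\Irr_k$, then $\pi\otimes\pi'$ occurs in the polynomials on $\C^{n\times2k}$, so its constituents lie in $\Irr_{2k}$. For a random matrix $U\in O(n)$ define
$$
\cE_k(U)=\sum_{\pi\in\Irr_k,\ \pi\text{ nontrivial}}d_\pi\|\E\pi(U)\|_{S_1}.
$$

\begin{tcolorbox}
\begin{Theorem}\label{thm:generic}
Let $U\in O(n)$ have law $\mu$ and assume that $\cE_{2k}(U)\leq\epsilon<1/2$. There is a continuous function $\rho$ on $O(n)$, with $|\rho-1|\leq2\epsilon$, such that $\rho\,d\mu$ is the law of a $k$-wise Haar matrix.
\end{Theorem}
\end{tcolorbox}

\begin{proof}
Let $dg$ be the Haar probability measure and put $\hat h(\pi)=\int h(g)\pi(g)\,dg$. The Fourier algebra $\mathcal A$ consists of the continuous functions for which $\|h\|_{\mathcal A}=\sum_\pi d_\pi\|\hat h(\pi)\|_{S_1}$ is finite, the sum being over all irreducible representations. It is a Banach algebra under pointwise multiplication, and $\|h\|_\infty\leq\|h\|_{\mathcal A}$ \cite{Eym64}. Let $Q$ be the projection of $\mathcal A$ that deletes the Fourier coefficients outside $\Irr_k$. It has norm one. Define
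$$
\phi(g)=\sum_{\pi\in\Irr_{2k}}d_\pi\tr\big(\E\pi(U)\,\pi(g)^*\big).
$$
This function is real, and $\|\phi-1\|_{\mathcal A}\leq\epsilon$. By Schur orthogonality,
\begin{equation}\label{eq:phi}
\int h\,d\mu=\int h\phi\,dg
\end{equation}
for every matrix coefficient $h$ of a representation in $\Irr_{2k}$, and hence for uniform limits of linear combinations of such functions.

The map $\rho\mapsto1-Q(\rho(\phi-1))$ is an $\epsilon$-contraction on the real functions in $Q\mathcal A$. Its fixed point satisfies $Q(\rho\phi)=1$ and $\|\rho-1\|_{\mathcal A}\leq\epsilon/(1-\epsilon)\leq2\epsilon$. In particular, $\rho$ is positive. If $h$ is a matrix coefficient of a representation in $\Irr_k$, then \eqref{eq:phi} applies to $h\rho$, and so
$$
\int h\rho\,d\mu=\int h\rho\phi\,dg=\int h\,Q(\rho\phi)\,dg=\int h\,dg.
$$
The choice $h=1$ shows that $\rho\,d\mu$ is a probability measure. For a polynomial $f$ and $X\in\R^{n\times k}$, the function $g\mapsto f(gX)$ is a finite sum of such matrix coefficients. Thus $gX$ has the same moments under $\rho\,d\mu$ as under $dg$. Since it is bounded, it has the same law.
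\end{proof}

\section{Shrinking on the null cone}\label{sec:cone}

Consider the cone $\cC=\{Z\in\C^{n\times k}:Z^TZ=0\}$, which is invariant under $O(n)$. Let $\mathcal P_\ell$ be the space of homogeneous polynomials of degree $\ell$ on $\C^{n\times k}$, and put
$$
N_\ell=\dim\mathcal P_\ell=\binom{nk+\ell-1}{\ell},\qquad\|f\|_{\cC}=\sup\{|f(Z)|:Z\in\cC,\ \|Z\|=1\}.
$$
Note that $N_\ell\geq\max\{n,\ell\}$ for $\ell\geq1$. For a random matrix $U\in O(n)$ define
$$
\beta_\ell(U)=\sup\big\{|\E f(UZ)|:f\in\mathcal P_\ell,\ \|f\|_{\cC}\leq1,\ Z\in\cC,\ \|Z\|=1\big\}.
$$
This is the norm of the operator $f\mapsto\E f(U\,\cdot)$ with respect to $\|\cdot\|_{\cC}$. Therefore
\begin{equation}\label{eq:submult}
\beta_\ell(U)\leq1\qquad\text{and}\qquad\beta_\ell(UU')\leq\beta_\ell(U)\beta_\ell(U').
\end{equation}
It follows that different degrees may be handled by different factors of a product.

We use the classical description of $\Irr_k$ for $n>2k$ (see \cite{KV78} or \cite{GW09}). Let $W\in\cC$ have the columns $e_{2j-1}+ie_{2j}$, $j\leq k$, and let $Z^{(j)}$ denote the first $j$ columns of a matrix $Z$. Every $\pi\in\Irr_k$ is realized on the span of the $O(n)$-orbit of a polynomial
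$$
f_\lambda(Z)=\prod_{j=1}^k\det\big((W^{(j)})^TZ^{(j)}\big)^{\lambda_j-\lambda_{j+1}},\qquad\lambda_1\geq\ldots\geq\lambda_k\geq\lambda_{k+1}=0,
$$
with integers $\lambda_j$. We call $\ell=\sum_j\lambda_j$ the degree of $\pi$. The spherical harmonics of degree $\ell$ correspond to $\lambda=(\ell,0,\ldots,0)$.

\begin{Lemma}\label{lem:beta}
If $\pi\in\Irr_k$ has degree $\ell$, then $\|\E\pi(U)\|_{2\to2}\leq d_\pi\beta_\ell(U)$. Consequently, $\cE_k(U)\leq\sum_{\ell\geq1}N_\ell^3\beta_\ell(U)$.
\end{Lemma}

\begin{proof}
Since $\overline W\in\cC$ and $f_\lambda(\overline W)\neq0$, irreducibility implies that $\|\cdot\|_{\cC}$ is a norm on the space of $\pi$. This norm is invariant, and hence so is its John ellipsoid. By Schur's lemma and John's theorem, it is within a factor $d_\pi$ of a multiple of the Hilbert norm. The operator $f\mapsto\E f(U\,\cdot)$ is the adjoint of $\E\pi(U)$, which gives the first claim. For the second, note that $\|\cdot\|_{S_1}\leq d_\pi\|\cdot\|_{2\to2}$ and that the dimensions of the representations of degree $\ell$ add up to at most $N_\ell$.
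\end{proof}

We now describe the shrinking step. Let $\cB$ be a partition of $[n]$ into blocks of size $b\geq k$. Denote by $O_{\cB}$ the block diagonal matrix whose blocks are independent and Haar distributed on $O(b)$. It uses $bn$ gates. For $Z\in\cC$ and $I\in\cB$, the complex symmetric matrix $S_I=Z_I^TZ_I$ has a Takagi factorization $S_I=u_I\Sigma_Iu_I^T$, where $u_I$ is unitary and $\Sigma_I$ is diagonal and nonnegative. Fix a measurable choice of it and put $R_I=\Sigma_I^{1/2}u_I^T$, so that $R_I^TR_I=S_I$. Let $Z^\flat$ be obtained from $Z$ by replacing each $Z_I$ with $R_I$, padded by zero rows.

\begin{Lemma}\label{lem:shrink}
If $Z\in\cC$ then $Z^\flat\in\cC$, and
$$
\|Z^\flat\|^2=\sum_{I\in\cB}\|S_I\|_{S_1}=\|Z\|^2-2\sum_{I\in\cB}\|\im(Z_I\overline{u_I})\|^2.
$$
Moreover, $\E f(O_{\cB}Z)=\E f(O_{\cB}Z^\flat)$ for every polynomial $f$.
\end{Lemma}

\begin{proof}
The matrices $Z$ and $Z^\flat$ have the same $S_I$, and $\sum_IS_I=Z^TZ=0$. Thus $Z^\flat\in\cC$. With $Y=Z_I\overline{u_I}$ we have $Y^TY=\Sigma_I$, and hence
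$$
\|R_I\|^2=\|S_I\|_{S_1}=\re\tr(Y^TY)=\|\re Y\|^2-\|\im Y\|^2=\|Z_I\|^2-2\|\im Y\|^2.
$$
Finally, $Z\mapsto\E f(O_{\cB}Z)$ is a polynomial that is invariant under the orthogonal group of each block. By the first fundamental theorem of invariant theory, it is a polynomial in the entries of the matrices $S_I$.
\end{proof}

Consider a product $U=U_t\cdots U_1$ and a unit vector $Z_0\in\cC$. For each $j$ set $Z_j=U_jZ_{j-1}$; if $U_j$ is of the form $O_{\cB}$, we allow ourselves to set $Z_j=U_jZ_{j-1}^\flat$ instead. The norms $\|Z_j\|$ do not increase. Applying Lemma~\ref{lem:shrink} successively to the polynomials $Z\mapsto\E f(U_t\cdots U_{j+1}Z)$ gives $\E f(UZ_0)=\E f(Z_t)$. By homogeneity,
\begin{equation}\label{eq:moment}
\beta_\ell(U)\leq\sup_{Z_0}\E\|Z_t\|^\ell.
\end{equation}

The construction needs one ingredient in a much smaller dimension. Call a random matrix $\xi\in O(M)$ \emph{subgaussian} if
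$$
\E\exp\inr{w,\xi x}\leq\exp\big(\|w\|_2^2\|x\|_2^2/M\big)\qquad\text{for all }w,x\in\R^M.
$$
A Haar matrix is subgaussian, and so is a random sign when $M=1$. From here until the end of Section~\ref{sec:high}, $M$ is the power of two in $[\log^{60}n,2\log^{60}n)$, and we assume that a subgaussian matrix of order $M$ that uses $\omega M$ gates is given.

\begin{tcolorbox}
\begin{Theorem}\label{thm:decay}
There is a random matrix $U\in O(n)$ that uses $Cn(\log n+\omega)$ gates and satisfies $\beta_\ell(U)\leq N_\ell^{-7}$ for every $\ell\geq1$. In particular, $\cE_k(U)\leq1/n$.
\end{Theorem}
\end{tcolorbox}

The last assertion follows from Lemma~\ref{lem:beta}, because $\sum_\ell N_\ell^{-4}\leq n^{-2}\sum_\ell\ell^{-2}$. The next three sections prove the first one.

\section{Mapping into well-spread vectors}\label{sec:spread}

The shrinking is reliable only if many blocks take part in it. We therefore begin by spreading the mass of a vector, with an exponentially small probability of failure.

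For a power of two $h$, split $[n]$ into consecutive blocks of size $h$. We say that $V\in O(n)$ is \emph{$(h,\delta)$-spreading} if $\|P_SVP_T\|_{2\to2}\leq C_0\delta^{1/4}$ whenever $S$ and $T$ are unions of blocks with $|S|,|T|\leq\delta n$. Here $C_0$ is a suitable absolute constant.

\begin{Theorem}\label{thm:spreading}
There are matrices $V_1,V_2\in O(n)$, each using $Cn\log n$ gates, such that $V_1$ is $(1,\delta)$-spreading for all $\delta\leq\log^{-16}n$, and $V_2$ is $(M,\delta)$-spreading for all $\delta\geq\log^{-16}n$.
\end{Theorem}

The proof is given in Appendix~\ref{app:spreading}. Let $F_1=\Xi'V_1\Xi$, where $\Xi$ and $\Xi'$ are diagonal matrices of independent signs. Let $F_2=\Xi'V_2\Xi$, where now $\Xi$ and $\Xi'$ are block diagonal, with independent copies of the given subgaussian matrix of order $M$ as blocks. Both $F_1$ and $F_2$ use $Cn(\log n+\omega)$ gates.

\begin{Lemma}\label{lem:flat}
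Let $n^{-1/20}\leq\delta\leq1$. Put $F=F_1$ if $\delta\leq\log^{-16}n$ and $F=F_2$ otherwise. For every $x\in\R^n$, with probability at least $1-2\exp(-\delta^3n)$,
$$
\|Fx\|_{[\delta^3n]}\leq C\delta^{1/4}\|x\|_2.
$$
\end{Lemma}

\begin{proof}
Write $F=\Xi'V\Xi$, let $h\in\{1,M\}$ be the block size, and assume that $\|x\|_2=1$. Suppose that a random vector $Y$ satisfies $\E\exp\inr{w,Y}\leq\exp(\|w\|_2^2/(\alpha n))$ for all $w$, where $\alpha\in\{\delta,\delta^2\}$. A union bound over a $1/2$-net of the $\alpha\delta n$-sparse unit vectors shows that, with probability at least $1-\exp(-\alpha\delta n)$,
\begin{equation}\label{eq:subg}
\|Y\|_{[\alpha\delta n]}\leq C\sqrt{\delta\log(e/\delta)}\leq C'\delta^{1/4}.
\end{equation}

Let $T$ be the union of the blocks $I$ with $\|x_I\|_2^2>h/(\delta n)$, so that $|T|\leq\delta n$. The vector $V\Xi(x-P_Tx)$ satisfies the above assumption with $\alpha=\delta$. Put $y=V\Xi x$ and let $S$ be the union of the blocks with $\|y_I\|_2^2>h/(\delta^2n)$, so that $|S|\leq\delta^2n$. On the event \eqref{eq:subg},
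$$
\|P_Sy\|_2\leq\|P_SVP_T\|_{2\to2}+\|V\Xi(x-P_Tx)\|_{[\delta^2n]}\leq C\delta^{1/4}.
$$
Given $y$, the vector $\Xi'(y-P_Sy)$ satisfies the assumption with $\alpha=\delta^2$. A second application of \eqref{eq:subg} completes the proof.
\end{proof}

\section{Polynomials of low degree}\label{sec:low}

\begin{tcolorbox}
\begin{Theorem}\label{thm:low}
There are a constant $c_0>0$ and a random matrix $U_{\rm low}\in O(n)$ that uses $Cn(\log n+\omega)$ gates, such that $\beta_\ell(U_{\rm low})\leq N_\ell^{-7}$ for $1\leq\ell\leq c_0n$.
\end{Theorem}
\end{tcolorbox}

We alternate between two partitions that form an expander. There is a power of two $b=b(k)\geq12k$ with the following property: for every large $n$ there are partitions $\cB_0,\cB_1$ of $[n]$, each into $a=n/b$ blocks of size $b$, such that the doubly stochastic matrix
$$
p_{JI}=|I\cap J|/b,\qquad I\in\cB_0,\ J\in\cB_1,
$$
has norm at most $1/\sqrt{4k}$ on vectors with mean zero. Indeed, identify $[n]$ with the edges of a $b$-regular bipartite expander, in which multiple edges are allowed. Such a graph is obtained from a fixed power of the Margulis graph \cite[Section~8]{HLW06}, by doubling the edges if $a$ is a square and by tensoring with the $2\times2$ all-ones matrix otherwise.

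Let $O_0,O_1,O_2,\ldots$ be independent, where $O_t$ has the law of $O_{\cB_0}$ for even $t$ and of $O_{\cB_1}$ for odd $t$. Set $Z_{t+1}=O_tZ_t^\flat$, using the partition of $O_t$ to define $Z_t^\flat$.

\begin{Lemma}\label{lem:local}
Let $\delta$ be smaller than a suitable constant and put $t_*=\lceil4\log_2(1/\delta)\rceil$. Let $Z_0\in\cC$ satisfy $\|Z_0\|\leq1$, and assume that $\|P_SZ_0\|^2\leq C\delta^{1/2}$ whenever $|S|\leq\delta^3n$. Then
$$
\PP\big(\|Z_{t_*+1}\|^2\leq C'\delta^{1/2}\big)\geq1-t_*\exp(-\delta^{19}n).
$$
\end{Lemma}

\begin{proof}
At time $t$, put $x_I=\|S_I\|_{S_1}$ for each block $I$ of the current partition. Thus $\sum_Ix_I=\|Z_{t+1}\|^2\leq1$. Let $h=\delta^{-4}/a$. We shall maintain numbers $0\leq y_I\leq\min\{x_I,h\}$, which represent the flat part of the mass, and follow the two quantities
$$
v_t=a\sum_Iy_I^2,\qquad e_t=\sum_I(x_I-y_I).
$$
By the Cauchy--Schwarz inequality, $\|Z_{t+1}\|^2\leq\sqrt{v_t}+e_t$. At time $0$, set $y_I=x_I$ if $\|(Z_0)_I\|^2\leq\delta^{-3}/a$, and $y_I=0$ otherwise. The blocks of the second kind contain at most $\delta^3n$ rows. Hence $v_0\leq\delta^{-3}$ and $e_0\leq C\delta^{1/2}$.

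\vspace{0.2cm}
\noindent\underline{Step 1: The update.} Condition on the past. For $i\in I$, the $i$-th row of $Z_{t+1}$ is $\theta_i^TR_I$, where $(\theta_i^T)_{i\in I}$ are the rows of a uniformly distributed $b\times k$ matrix with orthonormal columns. Put $\zeta_i=R_I^T\theta_i\theta_i^TR_I$. These matrices have rank at most one and are exchangeable within $I$, and
\begin{equation}\label{eq:zeta}
\sum_{i\in I}\zeta_i=S_I,\qquad\sum_{i\in I}\|\zeta_i\|_{S_1}=x_I,\qquad\E\|\zeta_i\|^2=\E\|R_I^T\theta_i\|_2^4\leq\frac{3x_I^2}{b^2}.
\end{equation}
For the last bound, observe that $\|R_I^T\theta\|_2^2$ is a nonnegative quadratic form in $\theta\in\R^k$ with trace $x_I$, and that $\E\inr{\theta_i,w}^4\leq3/b^2$ for every unit vector $w$.

For a block $J$ of the next partition we have $S_J'=\sum_{i\in J}\zeta_i$ and $x_J'=\|S_J'\|_{S_1}$. Let $\alpha_I=y_I/x_I$, with $0/0=0$, and define
$$
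Y_J=\sum_I\alpha_I\sum_{i\in I\cap J}\zeta_i,\qquad y_J'=\min\{x_J',\|Y_J\|_{S_1},h\},\qquad w_t=a\sum_J\|Y_J\|_{S_1}^2.
$$
By \eqref{eq:zeta}, $\sum_J\|S_J'-Y_J\|_{S_1}\leq e_t$. Also,
$$
x_J'-y_J'\leq\|S_J'-Y_J\|_{S_1}+(\|Y_J\|_{S_1}-h)_+\leq\|S_J'-Y_J\|_{S_1}+\|Y_J\|_{S_1}^2/h.
$$
Consequently,
\begin{equation}\label{eq:update}
v_{t+1}\leq w_t,\qquad e_{t+1}\leq e_t+\delta^4w_t.
\end{equation}

\vspace{0.2cm}
\noindent\underline{Step 2: The estimate on $w_t$.} We have $\E Y_J=\sum_Ip_{JI}\alpha_IS_I$. Since $\sum_IS_I=0$, the average of the matrices $\alpha_IS_I$ has norm at most $e_t/a$. The expansion property gives
$$
a\sum_J\|\E Y_J\|^2\leq\frac{v_t}{4k}+e_t^2.
$$
The centered matrices $\zeta_i-\E\zeta_i$ are independent across blocks. Within a block they are exchangeable and sum to zero, so their correlations are nonpositive. Therefore, by \eqref{eq:zeta},
$$
a\sum_J\E\|Y_J-\E Y_J\|^2\leq\frac{3v_t}{b}\leq\frac{v_t}{4k}.
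$$
As $\|\cdot\|_{S_1}^2\leq k\|\cdot\|^2$, we obtain $\E w_t\leq v_t/2+ke_t^2$.

Each $\|Y_J\|_{S_1}$ is at most $bh$. Resampling one block of $O_t$ changes the sequence $(\|Y_J\|_{S_1})_J$ by at most $2h$ in $\ell_1$, and hence changes $w_t$ by at most $4abh^2$. By the bounded differences inequality,
\begin{equation}\label{eq:w}
w_t\leq v_t/2+ke_t^2+\delta
\end{equation}
except with probability $\exp(-\delta^{18}n/(8b^3))\leq\exp(-\delta^{19}n)$.

\vspace{0.2cm}
\noindent\underline{Step 3: Iteration.} Assume that \eqref{eq:w} holds for all $t<t_*$. Since $e_t\leq1$, \eqref{eq:update} and \eqref{eq:w} yield $w_t\leq2^{-t-1}\delta^{-3}+2(k+1)$. Thus, for $t\leq t_*$,
$$
e_t\leq e_0+\delta+2(k+1)t_*\delta^4\leq(C+2)\delta^{1/2}.
$$
Using this bound in \eqref{eq:w} gives $v_{t_*}\leq2^{-t_*}\delta^{-3}+C''\delta\leq(C''+1)\delta$, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:low}.} Let $O_*=O_{\log_2n}\cdots O_1O_0$, which uses $Cn\log n$ gates. Fix $1\leq\ell\leq c_0n$, put $K=n/\ell$ and $\delta=K^{-1/20}$, and let $F\in\{F_1,F_2\}$ be as in Lemma~\ref{lem:flat}. Note that $t_*\leq\log_2n$, and that $K$ is as large as we wish if $c_0$ is small.

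Let $Z\in\cC$ be a unit vector. Apply Lemma~\ref{lem:flat} to the real and imaginary parts of its $k$ columns, and then Lemma~\ref{lem:local} to $Z_0=FZ$. Since $\delta^{19}n=K^{1/20}\ell$, the total probability of failure is at most $(4k+t_*)\exp(-K^{1/20}\ell)\leq K^{-\ell}$. By \eqref{eq:moment},
$$
\beta_\ell(O_*F)\leq(C'K^{-1/40})^{\ell/2}+K^{-\ell}\leq K^{-\ell/100}.
$$
On the other hand, $N_\ell\leq(e(k+1)K)^\ell\leq K^{2\ell}$. In view of \eqref{eq:submult}, we may take for $U_{\rm low}$ the product of $1400$ copies of $O_*F_1$ and $1400$ copies of $O_*F_2$. \qed

\section{Polynomials of high degree}\label{sec:high}

When $\ell$ is much larger than $n$, the moment in \eqref{eq:moment} is governed by the event that there is almost no shrinking. We show that this event requires a number of coincidences proportional to $n$. The first step is to extract a well-behaved deterministic matrix from Theorem~\ref{thm:low}.

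\begin{Lemma}\label{lem:equi}
For every $\epsilon\in(0,1)$ there are $\delta,b_0>0$, depending only on $k$ and $\epsilon$, such that the following holds for large $n$. If $\cB$ is a partition of $[n]$ into blocks of size $b\geq b_0$, then with probability $1-o(1)$ the matrix $V=U_{\rm low}$ satisfies
\begin{equation}\label{eq:equi}
\Big|\,\|P_TVx\|_2^2-\frac{|T|}{n}\|x\|_2^2\,\Big|\leq\epsilon\|x\|_2^2
\end{equation}
for every union of blocks $T$ and every $\delta n$-sparse $x\in\R^n$.
\end{Lemma}

\begin{proof}
Let $\sigma$ be the uniform measure on $S^{n-1}$, and let $p\geq0$ be a polynomial of degree at most $c_0n$ on the sphere. Denote by $p_\ell$ its component in the space of spherical harmonics of degree $\ell$, which has dimension $d\leq N_\ell$. The reproducing kernel gives $\|p_\ell\|_{L_2}\leq\sqrt d\int p\,d\sigma$, and $\|q\|_\infty\leq\sqrt d\,\|q\|_{L_2}$ for every $q$ in that space. By Lemma~\ref{lem:beta} and Theorem~\ref{thm:low}, for $x\in S^{n-1}$,
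$$
\E p(U_{\rm low}x)\leq\Big(1+\sum_{1\leq\ell\leq c_0n}N_\ell^2\beta_\ell(U_{\rm low})\Big)\int p\,d\sigma\leq2\int p\,d\sigma.
$$
Take $p(y)=(\|P_Ty\|_2^2-|T|/n)^{2s}$ with $s=\lfloor c_1n\rfloor$. By concentration on the sphere, $\int p\,d\sigma\leq(Cs/n)^s$. If $c_1=c_1(k,\epsilon)\leq c_0/4$ is small enough, Markov's inequality shows that \eqref{eq:equi} holds with $\epsilon/2$ for a fixed pair $(x,T)$, except with probability $2e^{-s}$. Now take a union bound over the $2^{n/b}$ sets $T$ and over $1/4$-nets of the unit spheres of all coordinate subspaces of dimension $\lfloor\delta n\rfloor$. These nets have at most $(9e/\delta)^{\delta n}$ points in total, so it suffices to take $\delta$ small and $b_0$ large.
\end{proof}

Set
$$
r=2k,\qquad\kappa=\frac1{32r^3},\qquad\epsilon=\frac{\kappa}{4r}.
$$
Let $\delta$ and $b_0$ be given by Lemma~\ref{lem:equi}. Fix a power of two $b\geq\max\{b_0,32r^2/(\kappa\delta)\}$, a partition $\cB$ into $a=n/b$ blocks of size $b$, and a realization $V$ of $U_{\rm low}$ that satisfies \eqref{eq:equi}. Define $U_{\rm high}=O'VO$, where $O$ and $O'$ are copies of $O_{\cB}$.

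\begin{tcolorbox}
\begin{Theorem}\label{thm:high}
There is a constant $c>0$ such that $\beta_\ell(U_{\rm high})\leq2(1+\ell/n)^{-cn}$ for every $\ell\geq1$.
\end{Theorem}
\end{tcolorbox}

\begin{proof}
Fix a unit vector $Z\in\cC$ and let $\Delta=1-\|(VOZ)^\flat\|^2$. We claim that there are constants $\eta_0,c'>0$ such that
\begin{equation}\label{eq:smallball}
\PP(\Delta\leq\eta)\leq(\eta/\eta_0)^{c'n}\qquad\text{for all }\eta>0.
\end{equation}
Granting this, \eqref{eq:moment} bounds $\beta_\ell(U_{\rm high})$ by $\exp(-\ell\eta/2)+(\eta/\eta_0)^{c'n}$. The theorem then follows by choosing $\eta=\eta_0(1+\ell/n)^{-1/2}$, since $t/\sqrt{1+t}\geq\log(1+t)$ for $t\geq0$. In proving \eqref{eq:smallball} we may assume that $\eta$ is smaller than any given constant.

\vspace{0.2cm}
\noindent\underline{Step 1: Reduction to a linear map.} Let $X=[\re Z,\im Z]\in\R^{n\times r}$, so that $\|X\|=1$. Suppose that $\Delta\leq\eta$. By Lemma~\ref{lem:shrink} there are unitary matrices $q_J$, $J\in\cB$, with
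$$
\sum_J\|P_JVO\im(Zq_J)\|^2\leq\eta.
$$
Each $q_J$ has a column $w$ with $\|Zw\|_2^2\geq1/k$. Since $(Zw)^T(Zw)=0$, the real and imaginary parts of $Zw$ have equal norms. Hence $\im(Zw)=Xv_J$, where $v_J=(\im w,\re w)$ belongs to the deterministic set
$$
\Omega=\{v\in S^{r-1}:\|Xv\|_2^2\geq1/r\}.
$$
Replace each $v_J$ by a nearest point in a $\sqrt\eta$-net of $\Omega$ that is contained in $\Omega$. For the resulting sequence $(v_J)$, define
$$
\cL(Y)=\sum_JP_JVYv_J\in\R^n,\qquad Y\in\R^{n\times r}.
$$
Then $\|\cL(Y)\|_2\leq\|Y\|$ for all $Y$, and $\|\cL(OX)\|_2\leq2\sqrt\eta$. There are at most $(3/\sqrt\eta)^{ra}$ such sequences. We fix one of them and estimate the probability of the last inequality.

We need the following form of \eqref{eq:equi}. If $Y$ has at most $\delta n$ nonzero rows and $\cB'\subset\cB$, then
\begin{equation}\label{eq:equi2}
\Big|\sum_{J\in\cB'}\|P_JVYv_J\|_2^2-\frac1a\sum_{J\in\cB'}\|Yv_J\|_2^2\Big|\leq2r\epsilon\|Y\|^2\leq\frac\kappa2\|Y\|^2.
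\end{equation}
Indeed, a sequence $(\lambda_J)$ in $[-1,1]$ is the difference of two averages of indicator functions. Thus, by \eqref{eq:equi}, the symmetric form $\sum_J\lambda_J(\inr{P_JVx,P_JVy}-\inr{x,y}/a)$ has norm at most $2\epsilon$ on each coordinate subspace of dimension at most $\delta n$. Apply this to every pair of columns of $Y$ and sum.

Call a block $I$ heavy if $\|X_I\|^2>b/(\delta n)$, and light otherwise. Write $X=X'+X''$, where $X'$ consists of the heavy blocks. It has at most $\delta n$ nonzero rows. We distinguish two cases, according to the size of
$$
\bar\kappa=\frac1a\sum_J\|X''v_J\|_2^2.
$$

\vspace{0.2cm}
\noindent\underline{Step 2: If $\bar\kappa\leq\kappa$, the event is empty.} The set $\cB'$ of blocks with $\|X''v_J\|_2^2\leq2\kappa$ has at least $a/2$ elements. Write a singular value decomposition $OX''=\sum_{j\leq r}\sigma_jx_jy_j^T$. For $J\in\cB'$ we have $\sigma_j|\inr{y_j,v_J}|\leq\sqrt{2\kappa}$ for every $j$, and so
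$$
\Big(\sum_{J\in\cB'}\|P_JVOX''v_J\|_2^2\Big)^{1/2}\leq\sum_{j\leq r}\sqrt{2\kappa}\,\|Vx_j\|_2=\frac1{4\sqrt r}.
$$
On the other hand, $\|X'v_J\|_2^2\geq1/r-2\kappa$ for $J\in\cB'$. By \eqref{eq:equi2},
$$
\sum_{J\in\cB'}\|P_JVOX'v_J\|_2^2\geq\frac12\Big(\frac1r-2\kappa\Big)-\frac\kappa2\geq\frac1{4r}.
$$
Thus $\|\cL(OX)\|_2\geq1/(4\sqrt r)>2\sqrt\eta$ for every realization of $O$.

\vspace{0.2cm}
\noindent\underline{Step 3: If $\bar\kappa>\kappa$, the event is unlikely.} Condition on the heavy blocks of $O$ and put $y=\cL(OX')$. For a light block, $(OX)_I$ has the law of $\Theta_IB_I$, where $B_I=(X_I^TX_I)^{1/2}$ and $\Theta_I$ is a uniformly distributed $b\times r$ matrix with orthonormal columns. Realize $\Theta_I$ through the polar decomposition $G_I=\Theta_I|G_I|$ of a matrix with independent $N(0,1/b)$ entries. The factor $|G_I|$ is independent of $\Theta_I$, and it has a positive continuous density near the identity. Hence the event that $\|\,|G_I|-\Id\|_{2\to2}\leq\sqrt\eta$ for all light $I$ has probability at least $(c\eta)^{r^2a}$.

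Let $Y$ be the matrix whose light blocks are $G_IB_I$ and whose heavy blocks vanish, and put $g=\cL(Y)$. On the event just described, $\|Y-OX''\|\leq\sqrt\eta$. By independence,
\begin{equation}\label{eq:compare}
\PP\big(\|\cL(OX)\|_2\leq2\sqrt\eta\big)\leq(c\eta)^{-r^2a}\,\PP\big(\|y+g\|_2\leq3\sqrt\eta\big).
\end{equation}

The vector $g$ is a centered Gaussian vector. Since $\cL$ is a contraction and $\|B_I\|^2\leq b/(\delta n)$, its covariance has operator norm at most $1/(\delta n)$. The blocks of $Y$ are independent and centered, and each has $b\leq\delta n$ rows. Applying \eqref{eq:equi2} to each block separately gives $\E\|g\|_2^2\geq\bar\kappa-\kappa/2\geq\kappa/2$. The covariance therefore has at least $d=\lceil\kappa\delta n/4\rceil$ eigenvalues that are at least $\kappa/(4n)$. Project onto $d$ corresponding eigenvectors and bound the density by its maximum. This gives
$$
\PP\big(\|y+g\|_2\leq3\sqrt\eta\big)\leq\Big(\frac{C\eta n}{\kappa d}\Big)^{d/2}\leq(C'\eta)^{\kappa\delta n/8}.
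$$
Combining this with \eqref{eq:compare} and summing over the sequences $(v_J)$,
$$
\PP(\Delta\leq\eta)\leq(3/\sqrt\eta)^{ra}(c\eta)^{-r^2a}(C'\eta)^{\kappa\delta n/8}\leq(C''\eta)^{\kappa\delta n/16},
$$
because $2r^2a\leq\kappa\delta n/16$ by the choice of $b$. This proves \eqref{eq:smallball}.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:decay}.} For $\ell\geq c_0n$ we have
$$
N_\ell\leq\big(e(1+\ell/(nk))\big)^{nk}\leq(1+\ell/n)^{Cn}.
$$
By Theorem~\ref{thm:high}, $\beta_\ell(U_{\rm high})\leq N_\ell^{-c}$ in this range. In view of \eqref{eq:submult} and Theorem~\ref{thm:low}, it suffices to multiply $U_{\rm low}$ by $\lceil7/c\rceil$ copies of $U_{\rm high}$. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:haar}}

In bounded dimension we use a Haar matrix, so assume that $n$ is large. We apply Theorem~\ref{thm:decay} twice.

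First, a Haar matrix of order $M$ is subgaussian and uses $M^2$ gates. Theorem~\ref{thm:decay} with $k=2$ and $\omega=M$ therefore gives, for every large power of two $n$, a matrix $U$ that uses $Cn\log^{60}n$ gates and has $\cE_2(U)\leq1/n$. By Theorem~\ref{thm:generic}, the law of $Ux$ is at most twice the uniform measure, for every unit vector $x$. Let $\eps$ be an independent sign. With $s=\|w\|_2^2/(2n)$,
$$
\E\exp\inr{w,\eps Ux}=1+\E\big(\cosh\inr{w,Ux}-1\big)\leq1+2(e^s-1)\leq e^{2s}.
$$
Thus $\eps U$ is subgaussian.

Next, use this construction in dimension $M$. It provides a subgaussian matrix with $\omega\leq C\log^{60}M\leq\log n$. Theorem~\ref{thm:decay}, with $2k$ in place of $k$, now gives a matrix $U$ that uses $C(k)n\log n$ gates and has $\cE_{2k}(U)\leq1/n$. By Theorem~\ref{thm:generic}, its law $\mu$ can be reweighted to a $k$-wise Haar law $\rho\,d\mu$. This law is carried by the same products of gates, which proves the first assertion.

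For the lower bound we follow \cite{Ail13}. Put $\Phi(U)=\sum_{i,j}U_{ij}^2\log_2(1/U_{ij}^2)$, so that $\Phi(\Id)=0$. Multiplication on the left by a gate that acts on the coordinates $i$ and $i'$ preserves each sum $U_{ij}^2+U_{i'j}^2$. It therefore increases $\Phi$ by at most $\sum_j(U_{ij}^2+U_{i'j}^2)=2$. If each column of $U$ is uniformly distributed on the sphere, Jensen's inequality gives
$$
\E\Phi(U)\geq-n\log_2\E\sum_iU_{i1}^4=n\log_2\frac{n+2}{3}.
$$
This completes the proof. \qed

\vspace{0.2cm}
Let us justify Remark~\ref{rem:sampling}. The matrices $V_1$, $V_2$ and $V$, in the dimensions $n$ and $M$, are fixed outcomes of random experiments that succeed with probability $1-o(1)$. Given these, $U$ is generated from independent signs and Haar matrices of small order. If all the experiments succeed, its conditional law is within $2/n$ in total variation of a $k$-wise Haar law with the same support. A mixture of $k$-wise Haar laws is again $k$-wise Haar. So the whole procedure, which takes polynomial time given Gaussian samples and real arithmetic, has error $o(1)$.

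\subsection{Proof of Theorem~\ref{thm:gauss}}

Let $p\geq2$ be a power of two. A standard Gaussian $p\times p$ matrix has the law of $O_2\Sigma O_1$, where $O_1$ and $O_2$ are Haar distributed, $\Sigma$ is the diagonal matrix of the singular values of a Gaussian matrix, and the three are independent. Replace $O_1$ and $O_2$ by independent $k$-wise Haar matrices $U_1$ and $U_2$ from Theorem~\ref{thm:haar}. For $X\in\R^{p\times k}$, the matrix $\Sigma U_1X$ has the law of $\Sigma O_1X$. Conditioning on it shows that $U_2\Sigma U_1X$ has the law of $O_2\Sigma O_1X$. Thus $U_2\Sigma U_1$ is $k$-wise Gaussian, and it can be applied in $C(k)p\log p$ operations.

In general, let $p\geq2$ be the smallest power of two that is at least $\min\{m,n\}$. Place $\lceil\max\{m,n\}/p\rceil$ independent copies of the above matrix side by side if $m\leq n$, and on top of one another if $m>n$. Then delete the superfluous rows and columns. By independence, the result is $k$-wise Gaussian, and it has the asserted cost. \qed

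\subsection{Proofs of the corollaries}

\noindent\textbf{Proof of Corollary~\ref{cor:norm}.} Put $\xi_x=\|Ax\|-\|x\|_2\E\|G\|$. For the Gaussian matrix it is known that $\|\xi_x-\xi_y\|_{\psi_2}\leq C\Lambda\|x-y\|_2$ for all $x,y$; see \cite{Sch06} and \cite[Section~11.1]{Ver18}. This statement involves only the law of $(\Gamma x,\Gamma y)$, so it holds for $A$. Since $\xi_0=0$, the claim follows from the generic chaining tail bound and the majorizing measures theorem \cite[Sections~8.5--8.6]{Ver18}. \qed

\vspace{0.2cm}
\noindent\textbf{Proof of Corollary~\ref{cor:binary}.} Let $T_\theta$ be a minimal $\theta$-net of $T$, and put $T'=(T-T)\cap\theta B_2^n$ and $s=\lfloor\delta m/\lambda\rfloor$. We use the generic embedding theorem of \cite{DMS21}, in the form stated in \cite[Theorem~2.1]{DMS22}. Suppose that $\theta<\delta$, that $m\geq C\lambda^2\delta^{-2}\log\cN(T,\theta)$, and that a fixed matrix $A$ satisfies
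$$
\sup_{x\in T_\theta-T_\theta}\Big|\frac{\sqrt{\pi/2}}{m}\|Ax\|_1-\|x\|_2\Big|\leq\delta,\qquad\sup_{x\in T_\theta}\|Ax\|_{[s]}\leq\lambda\sqrt s,\qquad\sup_{x\in T'}\|Ax\|_{[s]}\leq\delta\sqrt s.
$$
Then the desired inequality holds with $C\delta$ in place of $\delta$, with probability at least $1-2\exp(-c\delta^2m/\lambda^2)$ with respect to $\tau$.

Put $u=\delta\sqrt m/\lambda$. We may assume that $u\geq1$, since otherwise the assertion is vacuous for small $c_3$. Then $\log\cN(T,\theta)\lesssim u^2\lesssim s$ and $\E\|G\|_{[s]}\lesssim\sqrt{s\log(e\lambda/\delta)}$. Apply Corollary~\ref{cor:norm} to the norms $\|\cdot\|_1$, with $\Lambda=\sqrt m$, and $\|\cdot\|_{[s]}$, with $\Lambda=1$. With probability at least $1-6\exp(-u^2)$, the three suprema are bounded by absolute multiples of
$$
R\delta/\lambda,\qquad R\sqrt{s\log(e\lambda/\delta)},\qquad\theta\sqrt{s\log(e\lambda/\delta)}+\ell_*(T'),
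$$
respectively. The assumptions on $\lambda$, $\theta$ and $m$ make these small enough. It remains to rescale $\delta$ and adjust the constants. \qed

\appendix

\section{Proof of Theorem~\ref{thm:spreading}}\label{app:spreading}

Put $L=\log n$, and let $D_\eps$ denote a diagonal matrix of independent signs. All the matrices below are chosen at random, and each choice succeeds with probability $1-o(1)$.

\subsection{Small sets}

The lemma of Rudelson and Vershynin on Rademacher sums \cite[Section~3]{RV08}, applied to the rows of the Walsh--Hadamard matrix of order $p$, states that
$$
\E\max_{|S|\leq s}\|P_SHD_\eps HP_S\|_{2\to2}\leq C\sqrt{s/p}\,\log^2p.
$$
Let $p\leq n$. By Markov's inequality and a union bound over the dyadic values of $s$, with probability $1-O(1/L)$ the matrix $V_0=HD_\eps H$ satisfies
\begin{equation}\label{eq:RV}
\|P_SV_0P_T\|_{2\to2}\leq C\sqrt{s/p}\,L^4\qquad\text{for all }s\text{ and all }|S|,|T|\leq s.
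\end{equation}
For $p=n$ this is the required matrix $V_1$, because $\sqrt\delta L^4\leq\delta^{1/4}$ when $\delta\leq L^{-16}$.

\subsection{One small set and one large set}

Let $q$ be the power of two in $[L,2L)$, put $p=n/q$, and identify $\R^n$ with $\R^p\otimes\R^q$. The unions of blocks of size $M$ are then the sets $T\times[q]$, where $T$ ranges over a family $\mathcal S$ of subsets of $[p]$ with $\log_2|\mathcal S|=n/M\leq2pL^{-59}$. Fix $V_0\in O(p)$ satisfying \eqref{eq:RV}, and let $B=HD_\eps V_0$ with new signs. We claim that, with probability $1-o(1)$,
\begin{equation}\label{eq:asym}
\|P_TBP_F\|_{2\to2}\leq C\big(\sqrt{|T|/p}+L^{-4}\big)\qquad\text{for all }T\in\mathcal S\text{ and }|F|\leq L^{-25}p.
\end{equation}

Let $x$ be a unit vector with at most $L^{-25}p$ nonzero entries. Write $V_0x=y'+y''$, where $y'$ consists of the entries whose modulus exceeds $L^8/\sqrt p$. There are at most $L^{-16}p$ of them, so $\|y'\|_2\leq CL^{-4}$ by \eqref{eq:RV}. The function $\eps\mapsto\|P_THD_\eps y''\|_2$ is convex, has Lipschitz constant at most $L^8/\sqrt p$, and has second moment at most $|T|/p$. By Talagrand's concentration inequality \cite{Tal95}, it is at most $\sqrt{2|T|/p}+L^{-4}$, except with probability $2\exp(-cpL^{-24})$. Now take a union bound over $T\in\mathcal S$ and over $1/2$-nets of the unit spheres of the spaces $\R^F$. These nets have $\exp(O(pL^{-25}\log L))$ points in total, and \eqref{eq:asym} follows.

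\subsection{Two large sets}

Fix $B$ satisfying \eqref{eq:asym}. Let $W$ be block diagonal, with independent Haar blocks $W_1,\ldots,W_p\in O(q)$, and define
$$
V_2=(H\otimes\Id)\,W\,(B^T\otimes\Id).
$$
This matrix uses $Cn\log n$ gates, of which $W$ accounts for $pq^2\leq2nL$.

We use the noncommutative Khintchine inequality with matrix Gaussians of Haagerup and Thorbj{\o}rnsen \cite{HT99}, in the form given by Pisier \cite{Pis14}. If $a_j$ are $p\times p$ matrices and $G_j$ are independent $q\times q$ matrices whose entries are independent complex Gaussians of variance $1/q$, then
$$
\E\Big\|\sum_ja_j\otimes G_j\Big\|_{2\to2}\leq C\Big(1+\sqrt{\frac{\log(ep)}{q}}\Big)\max\Big\{\Big\|\sum_ja_ja_j^*\Big\|_{2\to2},\Big\|\sum_ja_j^*a_j\Big\|_{2\to2}\Big\}^{1/2}.
$$
The same bound holds with $W_j$ in place of $G_j$, by two applications of Jensen's inequality. First pass to the real parts. Then use that a real Gaussian matrix is the product of a Haar matrix and an independent positive matrix whose mean is $c_q\Id$, where $c_q$ is bounded below.

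Fix $S,T\in\mathcal S$, and put $\eta=\sqrt{\max\{|S|,|T|\}/p}+L^{-4}$. We have
$$
\Psi(W):=\|(P_S\otimes\Id)V_2(P_T\otimes\Id)\|_{2\to2}=\Big\|\sum_ja_j\otimes W_j\Big\|_{2\to2},\qquad a_j=(P_SHe_j)(P_TBe_j)^T.
$$
The columns of $H$ and of $B$ are orthonormal. Hence
$$
\Big\|\sum_ja_j^Ta_j\Big\|_{2\to2}\leq\max_j\|P_SHe_j\|_2^2=\frac{|S|}{p},\qquad\Big\|\sum_ja_ja_j^T\Big\|_{2\to2}\leq\max_j\|P_TBe_j\|_2^2\leq C\eta^2,
$$
where the last step uses \eqref{eq:asym}. Since $q\geq L$, we obtain $\E\Psi\leq C\eta$. The set $\{\Psi\leq2C\eta\}$ therefore has probability at least $1/2$.

By concentration in the Hamming metric of a product space \cite{Tal95}, with probability at least $1-2\exp(-pL^{-50})$ there is an element $W'$ of this set that differs from $W$ only on a set $F$ of at most $L^{-25}p$ blocks. In that case \eqref{eq:asym} gives
$$
\Psi(W)\leq\Psi(W')+2\|P_FB^TP_T\|_{2\to2}\leq C'\eta.
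$$
As $\log_2|\mathcal S|\leq2pL^{-59}$, this holds for all $S,T\in\mathcal S$ simultaneously with probability $1-o(1)$. Finally, if $|S|,|T|\leq\delta p$ and $\delta\geq L^{-16}$, then $\eta\leq2\delta^{1/4}$. \qed

\end{document}
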